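# Locally solving linear programs with edge orientations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear programs over a box in which every row and column has a bounded number of nonzero entries, of arbitrary signs. The goal is to satisfy *every* constraint up to a small constant error. Fractional low out-degree orientation is one very special program of this kind. We show that it is complete: any feasible sparse program can be solved by a constant-round deterministic local algorithm that makes a constant number of calls to any constant-factor approximation for edge orientation.

Using this reduction, we show that sparse linear programming has probe complexity $2^{\Theta(\sqrt{\log n})}$ in the local computation algorithm (LCA) model. To our knowledge, no sublinear bound was known. The same number of probes suffices to orient any bounded-degree graph with out-degree within one of the optimum. The reduction also applies in other models. It gives a fully dynamic solver whose amortized update time is any fixed iterate of the logarithm, and a massively parallel solver with $\operatorname{poly}(\log\log n)$ rounds and near-linear total memory.

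## 1 Introduction

Low out-degree orientation is a standard subroutine in distributed, dynamic and parallel graph algorithms. Mitrović, Rubinfeld and Singhal [MRS24] began its study in the LCA model, with the aim of bringing the out-degree close to the arboricity. For bounded-degree forests they gave an algorithm with a sublinear but polynomial number of probes, and they asked what can be done for other graph families.

Orientation is hard to compute locally because no vertex may be sacrificed. A few rounds of peeling satisfy most vertices, but satisfying all of them takes logarithmically many rounds, and a ball of that radius may contain the whole graph. The same difficulty arises for any sparse system of linear inequalities. We show that orientation already captures this general difficulty, and we determine how many probes it costs.

### 1.1 The problem of solving sparse programs

A *program* has a set $I$ of constraints and a set $J$ of variables, and asks for
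$$x\in[-1,1]^J\quad\text{with}\quad a_i\cdot x\le b_i\ \text{ for all } i\in I.$$
Rows are scaled so that $\sum_j|a_{ij}|\le1$. The *incidence graph* $H$ has vertex set $V=I\cup J$ and an edge $ij$ whenever $a_{ij}\ne0$. We write $n=|V|$, and call the program *$\Delta$-sparse* if $H$ has maximum degree at most $\Delta$.

Given a feasible program, we want an *$\epsilon$-solution*: a point $x\in[-1,1]^J$ with $a_i\cdot x\le b_i+\epsilon$ for every $i$. Examples include load balancing, mixed packing and covering, and $\ell_\infty$ regression over a box.

An *$r$-orientation* of a graph is one with all out-degrees at most $r$. Suppose $G$ has maximum degree at most $\Delta$ and has a $\rho$-orientation. Give each edge a variable $x(v,u)=-x(u,v)$, and call $(1+x(v,u))/2$ the *share* of $v$ in that edge. The program
$$\frac1\Delta\sum_{u\sim v}x(v,u)\le\frac{2\rho-\deg v}{\Delta}\qquad\text{for every vertex } v \tag{1}$$
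is feasible and $\Delta$-sparse. In an $\epsilon$-solution, each vertex has total share at most $\rho+\epsilon\Delta/2$. If $\epsilon<1/\Delta$, orienting each edge away from an endpoint with share at least $1/2$ gives a $2\rho$-orientation.

### 1.2 Our results

Our main result is a reduction in the opposite direction.

**Theorem 1.1 (Rephrasing of Theorem 3.1).** *Fix $\Delta$, $\epsilon$ and $\kappa$. An $\epsilon$-solution of any feasible $\Delta$-sparse program can be found deterministically with $O(1)$ LOCAL rounds and $O(1)$ calls to a $\kappa$-approximate orientation oracle, on bounded-degree graphs with $O(n)$ vertices.*

Together with a new orientation algorithm, the reduction settles the LCA complexity of the problem up to the constant in the exponent.

**Theorem 1.2 (Rephrasing of Theorems 4.1 and 4.3).** *There is a randomized LCA that finds an $\epsilon$-solution of any feasible $\Delta$-sparse program with*
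$$2^{O(\epsilon^{-9}\log^2\Delta\,\sqrt{\log n})}$$
*probes per query. Already for $\Delta=8$ and $\epsilon=0.1$, every LCA needs $2^{\Omega(\sqrt{\log n})}$ probes.*

For constant $\Delta$ and $\epsilon$ we can also approximately maximize a linear objective (Theorem 5.2). Applying Theorem 1.2 to (1) and rounding answers the question of [MRS24] for all bounded-degree graphs, including expanders.

**Theorem 1.3 (Rephrasing of Theorem 5.1).** *Given $\rho$ and a constant-degree graph that has a $\rho$-orientation, a randomized LCA finds a $(\rho+1)$-orientation with $2^{O(\sqrt{\log n})}$ probes per query.*

Since the reduction is deterministic and local, recent orientation algorithms in other models [DENS26, GG25] become solvers for linear programs.

**Theorem 1.4 (Rephrasing of Theorem 5.3).** *Fix $\Delta$ and $\epsilon$. An $\epsilon$-solution of a feasible $\Delta$-sparse program can be deterministically*

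1. *maintained under insertions and deletions of constraints in $O(\log^{(c)}n)$ amortized time, for every fixed $c$, where $\log^{(c)}$ is the $c$-fold logarithm;*
2. *computed in $\operatorname{poly}(\log\log n)$ rounds of massively parallel computation (MPC), with strongly sublinear local memory and $\tilde O(n)$ total memory.*

#### 1.2.1 Future directions

For constant $\epsilon$, our probe bound is $n^{o(1)}$ when $\log\Delta=o(\log^{1/4}n)$. We do not know whether this extends to all $\Delta=n^{o(1)}$, and we have not optimized the dependence on $\epsilon$. It would also be interesting to know which integer programs can be rounded within the same probe bound.

### 1.3 Related work

**Orientation in the LCA model:** The algorithm of [MRS24] $r$-orients a forest of degree $\Delta$ with $\Delta n^{1-\log_\Delta r+o(1)}$ probes. Levi and Rushkin [LR26] use $\tilde O(\alpha n/r^2)$ probes for arboricity $\alpha$ and $r=\Omega(\alpha\log n)$. The $\Omega(\sqrt n/r)$ lower bound of [MRS24] relies on large degrees. Our lower bound borrows its idea of a star whose edges look symmetric, but hides the center in a different way.

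**Local and dynamic linear programming:** Pure packing and pure covering programs of bounded degree have constant-round approximation schemes [KMW16]. This fails once both kinds of constraints appear [FKMS08]. Multiplicative weights [AHK12] solves our problem in $O(\epsilon^{-2}\log n)$ rounds, which is too many for the Parnas–Ron simulation [PR07] to give a sublinear LCA. Without a degree bound, packing and covering programs can be maintained in polylogarithmic amortized time under monotone updates, while the fully dynamic problem is conditionally hard [BKS23].

**Sources of our techniques:** Boosting a crude approximation by a first-order method is familiar from maximum flow [She13]. We compare a random walk with its reversal, in the spirit of the forward–backward martingale method [LZ88]. Passing to walks to amplify a gap recalls [Din07]. Our orientation subroutine is a sampled form of peeling [BE08]; other sampled forms appear in [GLM19, EMR22, LR26]. Rounding an orientation bit by bit with degree splitting was done by Su and Vu [SV20].

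## 2 Preliminaries

### 2.1 LCA model

We use the model of [RTVX11, ARVX12] with the conventions of [MRS24]. A query names a variable or an edge, and the algorithm returns its value or direction. Different queries share only a random string, and together their answers must form a valid solution with the stated probability.

Vertex IDs are known in advance. A probe asks for the degree of a vertex, for its $i$-th neighbor, or whether two vertices are adjacent. For a program, probes go to $H$ and also reveal the associated numbers $a_{ij}$ and $b_i$. Probe bounds are worst-case.

In one round of the LOCAL model, every vertex exchanges messages with its neighbors. An LCA can simulate $t$ rounds by reading a ball of radius $t$ [PR07]. Throughout, a real number fits in one word and arithmetic has unit cost.

### 2.2 Tools and notation

We write $\log$ for the base-2 logarithm and assume $\Delta\ge2$ and $0<\epsilon\le1/2$. "With high probability" means with probability $1-n^{-c}$ for any fixed $c$.

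We use the Azuma–Hoeffding inequality in the following form. If each of $k$ martingale differences lies, given the past, in an interval of length $c$, then their sum is at least $a>0$ with probability at most $\exp(-2a^2/(kc^2))$.

**Theorem 2.1 (Exponential weights [CL06, Theorem 2.2]).** *Let $z_1,\dots,z_T\in[-B,B]^d$ and $\theta>0$. Let $p_t$ be the distribution with $p_t(i)\propto\exp(-\theta\sum_{s<t}z_s(i))$. Then for every $i$,*
$$\sum_t\langle p_t,z_t\rangle\le\sum_tz_t(i)+\frac{\ln d}{\theta}+\frac{\theta B^2T}2 .$$

Our reduction passes through a weighted form of orientation. A *network* $\mathcal N$ consists of vertices and *arcs*. Each arc $e$ has a tail, a weight $p(e)\ge0$, and a reverse $\bar e$, with $\bar{\bar e}=e$. The head of $e$ is the tail of $\bar e$. We allow parallel arcs, loops, $e=\bar e$, and $p(e)\ne p(\bar e)$.

Let $E_v$ be the set of arcs with tail $v$. We require $p(E_v)\le1$. The network has *degree at most $d$* if $|E_v|\le d$ for all $v$, and we always take $d\ge2$. A probe to $v$ returns $E_v$ as an ordered list, with weights and reverses.

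A *cover* is a set $F$ of arcs that contains $e$ or $\bar e$ for every arc $e$. Its *load* is $\max_vp(F\cap E_v)$.

## 3 Reducing linear programs to orientation

**Theorem 3.1.** *For every $\kappa\ge1$ there are integers*
$$k=O\big(\epsilon^{-2}\log(\kappa\epsilon^{-1}\log\Delta)\big),\qquad T=O(\epsilon^{-2}k^2\log\Delta),\qquad \rho<2\Delta^k,$$
*and a deterministic algorithm that finds an $\epsilon$-solution of any feasible $\Delta$-sparse program in $T$ phases. Each phase uses $O(k)$ LOCAL rounds on $H$ and one oracle call.*

*The oracle receives a simple graph that has a $\rho$-orientation, and may return any $\kappa\rho$-orientation of it. This graph has maximum degree $\Delta^{O(k)}$, consists of $\Delta^{O(k)}$ copies of each vertex of $H$, and joins only copies of vertices at distance at most $k$.*

In the algorithm, each variable keeps a distribution over its own constraints and plays a best response to it. These distributions define a random walk on $H$. Consider the walks that pass through a lot of violation. We show that an unknown feasible point selects one direction of each such walk, in such a way that the selected walks are very unlikely from every starting vertex.

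Finding such a selection is an orientation problem. Any approximate solution to it can then replace the feasible point in telling the variables how to update their distributions. Each variable chooses among at most $\Delta$ constraints, so the number of phases does not depend on $n$.

To make this precise, let $P$ be the transition matrix of a Markov chain that moves along edges of $H$. A *flow* is a function on ordered adjacent pairs with $\omega(v,u)=-\omega(u,v)$. Its *drift* is
$$\partial_P\omega(v)=\sum_uP(v,u)\,\omega(v,u).$$

Let $g:V\to[-2,2]$ and $0<\eta<1$. For a walk $\gamma=(\gamma_0,\dots,\gamma_k)$ in $H$, put $g(\gamma)=\frac1{k+1}\sum_{s=0}^kg(\gamma_s)$. Call $\gamma$ *heavy* if $g(\gamma)>\eta$.

The heavy walks are the arcs of a network $\mathcal N(P,g)$ on $V$, of degree at most $\Delta^k$. The tail of $\gamma$ is $\gamma_0$, its reverse is the reversed walk, and its weight is $\prod_{s<k}P(\gamma_s,\gamma_{s+1})$.

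**Proposition 3.2.** *Let $k\ge4/\eta$.*

*(a) If some flow $\xi$ satisfies $|\xi|\le2$ and $\partial_P\xi\ge g$, then $\mathcal N(P,g)$ has a cover of load at most $e^{-\eta^2k/32}$.*

*(b) From any cover of $\mathcal N(P,g)$ of load at most $\eta$, one can compute in $O(k)$ rounds a flow $\omega$ with $|\omega|\le4k$ and $\partial_P\omega\ge g-5\eta$.*

**Proposition 3.3.** *Let $\mathcal N$ have $n$ vertices, degree at most $d$, and a cover of load at most a given $\delta\in(0,1]$. Put $L=\lceil\log d\rceil$ and $\rho=2^L$. There is a simple graph $G$, on at most $16d^3$ copies of each vertex, such that:*

1. *$G$ has maximum degree at most $\rho/\delta$ and has a $\rho$-orientation;*
2. *every $\kappa\rho$-orientation of $G$ yields a cover of load at most $4\delta(1+\kappa L)$.*

*The edges at copies of $v$ lead to copies of heads of arcs in $E_v$, and are determined by probing $v$ and those heads. Their directions determine which arcs of $E_v$ are in the cover.*

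We first deduce the theorem from these two propositions.

*Proof of Theorem 3.1 assuming Propositions 3.2 and 3.3.* Ignore empty constraints and set unused variables to $0$. Scale each row up so that $\sum_j|a_{ij}|=1$, and replace $b_i$ by $\min\{b_i,1\}$. This preserves feasibility and can only increase violations. Feasibility gives $b_i\ge-1$, so $|a_i\cdot x-b_i|\le2$ on the box.

Put $\eta=\epsilon/11$. Choose the least $k\ge4/\eta$ with
$$4e^{-\eta^2k/32}\big(1+\kappa\lceil k\log\Delta\rceil\big)\le\eta. \tag{2}$$
This $k$ has the claimed order. We run Algorithm 1.

> **Algorithm 1: Solving a program using covers**
>
> Put $T=\lceil32k^2\eta^{-2}\ln\Delta\rceil$ and $\theta=\eta/(16k^2)$. For $t=1,\dots,T$:
>
> 1. For each edge $ij$ of $H$, let $P_t(i,j)=|a_{ij}|$ and $P_t(j,i)\propto\exp\big(-\theta\sum_{s<t}\omega_s(j,i)\big)$, normalized over the neighbors $i$ of $j$.
> 2. Let $x^t_j\in\{-1,1\}$ minimize $x_j^t\sum_iP_t(j,i)\operatorname{sgn}(a_{ij})$.
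> 3. Let $g_t(i)=a_i\cdot x^t-b_i$ for constraints, and $g_t(j)=0$ for variables.
> 4. Find a cover of $\mathcal N(P_t,g_t)$ of load at most $\eta$.
> 5. Convert it into a flow $\omega_t$ by Proposition 3.2(b).
>
> Output $x=\frac1T\sum_tx^t$.

**The cover can be found.** Let $x^*$ be a feasible point. Define a flow by $\xi(i,j)=\operatorname{sgn}(a_{ij})(x^t_j-x^*_j)$ for $i\in I$ and $j\in J$. Then $|\xi|\le2$. At a constraint,
$$\partial_{P_t}\xi(i)=a_i\cdot(x^t-x^*)\ge g_t(i).$$
At a variable, the choice in step 2 gives
$$\partial_{P_t}\xi(j)=(x^*_j-x^t_j)\sum_iP_t(j,i)\operatorname{sgn}(a_{ij})\ge0=g_t(j).$$
So Proposition 3.2(a) applies. By Proposition 3.3 and (2), one oracle call implements step 4.

**The output is an $\epsilon$-solution.** Apply Theorem 2.1 at a variable $j$, with $z_t(i)=\omega_t(j,i)$ and $B=4k$. Each of its two error terms is at most $\eta T/2$. Hence, for every neighbor $i$ of $j$,
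$$\sum_t\omega_t(j,i)\ge\sum_t\partial_{P_t}\omega_t(j)-\eta T\ge-6\eta T.$$
By antisymmetry, $\sum_t\omega_t(i,j)\le6\eta T$. The transition probabilities out of a constraint do not change with $t$. Therefore every constraint satisfies
$$a_i\cdot x-b_i=\frac1T\sum_tg_t(i)\le5\eta+\frac1T\sum_j|a_{ij}|\sum_t\omega_t(i,j)\le11\eta=\epsilon.\qquad\square$$

### 3.1 Proof of Proposition 3.2

Write $\mathbb E_v$ for expectation over a $k$-step $P$-walk $\gamma$ started at $v$.

**Part (a).** Let $F$ be the set of heavy walks with $\sum_{s<k}\xi(\gamma_s,\gamma_{s+1})\le0$. Reversal negates this sum, so $F$ is a cover. For a walk started at $v$, consider
$$M=\sum_{s<k}\big(\partial_P\xi(\gamma_s)-\xi(\gamma_s,\gamma_{s+1})\big).$$
This is a sum of martingale differences, each lying in an interval of length $4$ given the past. If $\gamma\in F$, then
$$M\ge\sum_{s<k}g(\gamma_s)\ge\eta(k+1)-2\ge\eta k/2.$$
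By Azuma–Hoeffding, this has probability at most $e^{-\eta^2k/32}$.

**Part (b).** Let $F$ be the given cover. For every walk of length $k$, define
$$\Phi(\gamma)=2\cdot\mathbf 1[\bar\gamma\in F]-2\cdot\mathbf 1[\gamma\in F].$$
Then $\Phi(\bar\gamma)=-\Phi(\gamma)$. There are three cases:

- If $\gamma$ is not heavy, then $\Phi(\gamma)=0\ge g(\gamma)-\eta$.
- If $\gamma$ is heavy and $\gamma\notin F$, then $\Phi(\gamma)=2\ge g(\gamma)$.
- If $\gamma\in F$, then $\Phi(\gamma)\ge g(\gamma)-4$.

The last case has probability at most $\eta$ from every starting vertex, so
$$\mathbb E_v\Phi(\gamma)\ge\mathbb E_vg(\gamma)-5\eta. \tag{3}$$

We next write the left side of (3) as a drift, by moving the starting point from one end of the walk to the other.

For $0\le s\le k$, let $\mu_s(v)$ be the expectation of $\Phi(\gamma)$ when $(\gamma_s,\dots,\gamma_0)$ and $(\gamma_s,\dots,\gamma_k)$ are independent $P$-walks from $v$. Thus $\mu_0(v)=\mathbb E_v\Phi(\gamma)$ and $\mu_k=-\mu_0$.

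For $s<k$ and adjacent $v,u$, let $W_s(v,u)$ be the expectation of $\Phi(\gamma)$ when $(\gamma_s,\dots,\gamma_0)$ and $(\gamma_{s+1},\dots,\gamma_k)$ are independent $P$-walks from $v$ and $u$, respectively. Conditioning on one step gives
$$\mu_s(v)=\sum_uP(v,u)W_s(v,u),\qquad \mu_{s+1}(v)=\sum_uP(v,u)W_s(u,v).$$
Hence the flow
$$\omega'(v,u)=\frac12\sum_{s<k}\big(W_s(v,u)-W_s(u,v)\big)$$
has drift $\frac12(\mu_0-\mu_k)=\mu_0$. Also $|\omega'|\le2k$.

It remains to replace the average of $g$ along the walk by its value at the start. Let
$$h=\frac1{k+1}\sum_{s=1}^k\sum_{t=0}^{s-1}P^tg,\qquad\omega''(v,u)=h(v)-h(u).$$
Then $|h|\le k$, so $|\omega''|\le2k$. Telescoping gives
$$\partial_P\omega''(v)=h(v)-Ph(v)=g(v)-\mathbb E_vg(\gamma).$$
By (3), the flow $\omega=\omega'+\omega''$ has the required properties. Its value on an edge depends only on data within distance $O(k)$. $\square$

### 3.2 Proof of Proposition 3.3

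Let $F^*$ be a cover of load at most $\delta$. We begin by selecting three kinds of arcs $e$:

- Those with $p(\bar e)>\delta$. They must belong to $F^*$, so they contribute load at most $\delta$.
- Those with $p(e)\le\delta/\rho$. They contribute at most $\delta$.
- Loops with $p(e)\le p(\bar e)$. By comparison with $F^*$, they contribute at most $2\delta$.

Call a pair $\{e,\bar e\}$ *open* if neither arc was selected. Its ends are distinct, and both weights lie in $(\delta/\rho,\delta]$. An arc of an open pair has *class* $a\in\{1,\dots,L\}$ if $\delta2^{-a}<p(e)\le\delta2^{1-a}$. A vertex is the tail of at most $2^a/\delta$ arcs of class $a$, and at most $2^a$ of them are in $F^*$.

The vertices of $G$ are the tuples $(v,a,y,z)$ with $1\le a\le L$, $y\in\mathbb Z_{2^a}$ and $z\in\mathbb Z_{\rho^2}$.

Consider an open pair, where $e$ goes from $u$ to $v$ and $u$ has the smaller ID. Let $e$ and $\bar e$ have classes $a$ and $b$, and let $i\in\{0,\dots,\rho-1\}$ be the position of $e$ in $E_u$. For all $0\le w<\rho$ and $z\in\mathbb Z_{\rho^2}$, join
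$$(u,\ a,\ w\bmod2^a,\ z)\quad\text{to}\quad(v,\ b,\ w\bmod 2^b,\ z+i\rho+w).$$
We call these $\rho^3$ edges the *bundle* of the pair. The endpoints of an edge determine $i$, $w$ and $z$, so $G$ is simple.

A vertex $(v,a,y,z)$ meets exactly $\rho2^{-a}$ edges for each class-$a$ arc in $E_v$. Its degree is therefore at most $\rho/\delta$. For each open pair, take one of its arcs in $F^*$ and orient the bundle away from the copies of that arc's tail. All out-degrees are then at most $2^a\cdot\rho2^{-a}=\rho$.

Now take any $\kappa\rho$-orientation of $G$. Select an arc of an open pair if at least half of the bundle points away from the copies of its tail. This completes a cover.

There are $2^a\rho^2$ vertices of the form $(v,a,\cdot,\cdot)$. So the number of selected class-$a$ arcs in $E_v$ is at most
$$\frac{2^a\rho^2\cdot\kappa\rho}{\rho^3/2}=2^{a+1}\kappa,$$
and their total weight is at most $4\kappa\delta$. Summing over the $L$ classes and adding the initial $4\delta$ gives the bound. The locality statements follow from the construction. $\square$

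## 4 Linear programs in the LCA model

### 4.1 Lower bound for sparse programs

**Theorem 4.1.** *Fix an integer $r\ge1$. An LCA that $r$-orients every $n$-vertex forest of maximum degree at most $4r$ with probability at least $0.9$ needs $2^{\Omega(\sqrt{\log n})}$ probes per query. The same bound holds for finding $0.1$-solutions of feasible $8$-sparse programs.*

The second statement follows from the first with $r=2$, using (1) with $\rho=1$. We index each variable by the smaller endpoint of its edge and the position of the edge in that endpoint's list, leaving unused indices isolated. A probe to the program then costs $O(1)$ probes to the forest.

The proof uses a random tree in which it is hard to go deep. Let $m$ be large, $p=1/(100m)$ and $s=\lfloor\sqrt m/20\rfloor$. Start with the complete $(4r-1)$-ary tree of depth $2m$. For each vertex $y$ and each $0\le j<2m$, draw an independent bit $\tau(y,j)$ that equals $1$ with probability $p$. If it is $1$, delete all descendants of $y$ at distance more than $j$ from $y$.

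Call the resulting tree $B$. Each of its vertices is a leaf or keeps all its children. An *explorer* first visits the root, and then repeatedly visits a child of some visited vertex. On each visit it learns whether the vertex is a leaf.

**Claim 4.2.** *An explorer that visits at most $q$ vertices reaches depth $2m$ with probability $\sigma\le q4^{-s}$.*

*Proof.* For $a\le b$, let $Y(a,b)$ be the set of depth-$a$ vertices with a visited descendant at depth $b$, counting each vertex as its own descendant. Let $\nu(a,b)=\mathbb E|Y(a,b)|$. Then $\nu(a,2m)\ge\sigma$ for all $a$. We show that for $a\le b<2m$,
$$\nu(a,b)\ge\nu(a,b+1)+p\sum_{c=0}^a\nu(c,b+1). \tag{4}$$

Fix $b$, and call a vertex $y$ of depth $c\le b$ *marked* if $\tau(y,b-c)=1$. Let $\mathcal E_y$ be the event that $y\in Y(c,b)$ and no proper ancestor of $y$ is marked. This event holds whenever $y\in Y(c,b+1)$.

The event $\mathcal E_y$ is independent of $\tau(y,b-c)$, because that bit has no effect on the explorer before it first visits a depth-$b$ descendant of $y$. So the expected number of marked vertices $y$ of depth at most $a$ for which $\mathcal E_y$ holds is at least $p\sum_{c\le a}\nu(c,b+1)$.

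These vertices have disjoint subtrees, and each subtree contains a member of $Y(a,b)\setminus Y(a,b+1)$. Since $Y(a,b+1)\subseteq Y(a,b)$, this proves (4).

We have $\sum_{c=0}^a\binom{c+i}i=\binom{a+i+1}{i+1}$. With (4) and Pascal's rule, induction on $t$ gives
$$\nu(a,2m-t)\ge\sigma\sum_{i\ge0}p^i\binom ti\binom{a+i}i\qquad\text{for } a\le2m-t.$$
Take $a=t=m$ and keep only the term $i=s$. Then $q\ge\nu(m,m)\ge\sigma(pm^2/s^2)^s\ge\sigma4^s$. $\square$

*Proof of Theorem 4.1.* Choose $m$ maximal with $(4r)^{2m+2}\le\sqrt n$, so that $s=\Omega(\sqrt{\log n})$. Suppose an LCA uses $q\le2^s$ probes.

Join a center $o$ to the roots of $4r$ independent copies of $B$. This tree has at most $\sqrt n$ vertices. Pad it to $n$ vertices with isolated ones, and permute the IDs and all adjacency lists uniformly at random. Consider the query of an edge $\{o,u\}$.

**Far probes do not help.** A vertex is *known* if it is an endpoint of the query or was returned by a probe. Modify the algorithm so that every probe naming an unknown vertex is answered as if that vertex were isolated. If necessary, stop after $q$ probes with an arbitrary answer.

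Given the modified transcript, the IDs of the unknown tree vertices are uniform among the remaining IDs. So the modified algorithm names one of them with probability $O(q/\sqrt n)=o(1)$. Otherwise it agrees with the original algorithm.

**The edge looks symmetric.** Compare our input with a symmetric one, in which $o$ and $u$ are the adjacent roots of two independent copies of $B$. On the symmetric input, the modified algorithm orients the edge away from $o$ with probability exactly $1/2$.

In the real input, the side of $u$ is a copy of $B$. The side of $o$, cut off at depth $2m$, is distributed as $B$ conditioned on all bits of its root being $0$. This condition fails with probability at most $2mp=0.02$. So we can couple the two inputs to agree, with probability at least $0.98$, except below depth $2m$ on the side of $o$.

On the symmetric input, the modified algorithm acts on the side of $o$ as an explorer with at most $q+1$ visits. Indeed, the known vertices form a subtree, so adjacency probes between them reveal nothing. By Claim 4.2, it reaches depth $2m$ with probability $o(1)$.

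Thus, for large $n$, the original algorithm orients each edge at $o$ outward with probability at least $0.4$. The expected out-degree of $o$ is at least $1.6r$. For a correct algorithm it is at most $r+0.1\cdot4r=1.4r$, a contradiction. $\square$

### 4.2 Algorithm for sparse programs

**Theorem 4.3.** *There is an LCA that, with high probability, finds an $\epsilon$-solution of a feasible $\Delta$-sparse program with $2^{O(\epsilon^{-9}\log^2\Delta\sqrt{\log n})}$ probes per query.*

We need an LCA for step 4 of Algorithm 1. The optimal load in that step decays exponentially in $k$, so it is enough to achieve a fixed power of it.

**Proposition 4.4.** *Let $\beta\ge1$ be an integer. Suppose a network has $n\ge2$ vertices, degree at most $d$, and a cover of load at most $2^{-128\beta-2}$. An LCA with $(2^\beta d)^{O(\sqrt{\log n}+\log d)}$ probes per query finds a cover of load at most $32\cdot4^{-\beta}$, with probability at least $1-\exp(-4^{\sqrt{\log n}})$.*

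*Proof of Theorem 4.3 assuming Proposition 4.4.* Run Algorithm 1 with
$$\eta=\epsilon/11,\qquad\beta=\big\lceil\tfrac12\log(32/\eta)\big\rceil,\qquad k=\big\lceil32(128\beta+2)/\eta^2\big\rceil .$$
By Proposition 3.2(a), each network meets the hypothesis of Proposition 4.4 with $d=\Delta^k$, and that proposition implements step 4. The rest of the analysis of Algorithm 1 did not use (2), so it is unchanged.

If $k\log\Delta>\sqrt{\log n}$, the claimed bound allows us to read the whole input. Otherwise, one value of $\sum_{s\le t}\omega_s$ is computed from $\Delta^{O(k\sqrt{\log n})}$ probes and values of $\sum_{s<t}\omega_s$. Each phase uses its own part of the shared random string.

The total cost is $\Delta^{O(kT\sqrt{\log n})}$, where
$$kT=O\big(\epsilon^{-8}\log^3(1/\epsilon)\log\Delta\big)=O(\epsilon^{-9}\log\Delta).$$
Here $T$ is polylogarithmic in $n$, so the failure probability is at most $T\exp(-4^{\sqrt{\log n}})=n^{-\omega(1)}$. $\square$

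We prove Proposition 4.4 in two steps. First we improve on the trivial orientation when the maximum degree is far above the optimal out-degree. Then we create such a gap by taking a power of the network.

#### 4.2.1 Orientation when the gap is large

**Proposition 4.5.** *Let $G$ have at most $N$ vertices, maximum degree at most an integer $D$, and a $\rho$-orientation. Let $m\ge\max\{2,\sqrt{\log N}\}$ be an integer with $D\ge2^{64m}\rho$. An LCA with $2^{O(m)}$ probes per query finds a $(6\cdot4^{-m}D)$-orientation, with probability at least $1-\exp(-4^m)$.*

*Proof.* Put $R=16m$. Give each vertex $D$ *ports*: one for each incident edge, and the rest dummies. Each vertex has levels $\ell_0(v),\dots,\ell_R(v)$. A port of $v$ is *$t$-high* if it leads to a neighbor $u$ with $\ell_t(u)\ge\ell_t(v)$. Dummy ports are never high.

In each round of Algorithm 2, a vertex tests a single port, drawn with a bias toward ports that were high in the past.

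> **Algorithm 2: One run of the orientation algorithm**
>
> $\mathrm{Draw}_0(v)$ returns a uniformly random port.
>
> $\mathrm{Draw}_{t+1}(v)$ runs $\mathrm{Draw}_t(v)$ twice independently and flips a fair coin. It returns the second port if that port is $t$-high and the coin is heads. Otherwise it returns the first port.
>
> Set $\ell_0(v)=0$. In round $t=0,\dots,R-1$, run $\mathrm{Draw}_t(v)$ with shared random bits reserved for $(v,t)$. Set $\ell_{t+1}(v)=\ell_t(v)+1$ if the result is $t$-high, and $\ell_{t+1}(v)=\ell_t(v)$ otherwise.
>
> Orient each edge away from an endpoint at which its port is $t$-high for at least $R/2$ values of $t<R$, breaking ties by ID.

In every round an edge is high at one of its ends, so the orientation is well defined. Levels needed inside a draw are recomputed from their own reserved bits. If $C_t$ bounds the probe cost of both $\mathrm{Draw}_t$ and $\ell_t$, then $C_0=0$ and $C_{t+1}\le4C_t+2$. So a query costs $2^{O(m)}$ probes.

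Fix a vertex $v$. Let $\pi_t$ be the distribution of $\mathrm{Draw}_t(v)$ given all rounds before $t$. Let $h_t(e)$ indicate that port $e$ is $t$-high, and let $q_t=\sum_e\pi_t(e)h_t(e)$. Then
$$\pi_{t+1}(e)=\pi_t(e)\Big(1+\frac{h_t(e)-q_t}2\Big). \tag{5}$$
In particular, $\pi_t(e)\le(3/2)^R/D$, and the same bound holds at every vertex.

**Levels stay low.** A vertex rises to level $i$ only by drawing a neighbor that already has level at least $i-1$. So if $\ell_R(v)\ge m$, there are a walk $v=v_0,\dots,v_m$ and rounds $t_1>\dots>t_m$ such that $v_{i-1}$ drew $v_i$ in round $t_i$. The rounds are distinct, so a fixed walk and choice of rounds occur with probability at most $((3/2)^R/D)^m$.

The $\rho$-orientation writes the adjacency matrix as $M+M^{\mathsf T}$, where $M$ has row sums at most $\rho$ and column sums at most $D$. The adjacency matrix thus has operator norm at most $2\sqrt{\rho D}$, and at most $\sqrt N(2\sqrt{\rho D})^m$ walks of length $m$ start at $v$. Using $\sqrt{\rho/D}\le4^{-R}$ and $2(3/8)^R\le2^{-R}$, we get
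$$\Pr[\ell_R(v)\ge m]\le2^R\sqrt N\big(2(3/8)^R\big)^m\le2^{16m+m^2/2-16m^2}\le4^{-m}. \tag{6}$$

**Low levels give small out-degree.** Let $Q=\sum_{t<R}q_t$, and let $\phi D$ be the out-degree of $v$. Since $1-q/2\ge2^{-q}$ on $[0,1]$, the factor in (5) is at least $(3/2)^{h_t(e)}2^{-q_t}$. Each outgoing port therefore has $\pi_R(e)\ge(3/2)^{8m}2^{-Q}/D$. As $\pi_R$ sums to one and $(3/2)^8>16$,
$$\phi\le16^{-m}2^Q.$$

Given the past, the level of $v$ rises in round $t$ with probability $q_t$. Since $2^q(1-3q/4)\le1$ on $[0,1]$, it follows that $\mathbb E[2^Q4^{-\ell_R(v)}]\le1$. Together with (6), this gives
$$\mathbb E\phi\le16^{-m}4^m+4^{-m}=2\cdot4^{-m}.$$

**Amplification.** Perform $64^m$ independent runs and orient each edge by majority, breaking ties by ID. The final out-degree of a vertex is at most twice its average over the runs. By Hoeffding's inequality, the average of $\phi$ exceeds $3\cdot4^{-m}$ with probability at most $\exp(-2\cdot4^m)$. A union bound over $N\le2^{m^2}\le\exp(4^m)$ vertices completes the proof. $\square$

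#### 4.2.2 Proof of Proposition 4.4

The power $\mathcal N^K$ has the same vertices as $\mathcal N$. Its arcs are the walks $(e_1,\dots,e_K)$ in $\mathcal N$, with weight $\prod_ip(e_i)$ and reverse $(\bar e_K,\dots,\bar e_1)$. Note that $(\mathcal N^K)^2=\mathcal N^{2K}$. The next claim shows that covers can be raised to powers, and that they also have locally computable square roots.

**Claim 4.6.** *(a) If $\mathcal N$ has a cover of load at most $\delta$ and $K$ is even, then $\mathcal N^K$ has a cover of load at most $(4\delta)^{K/2}$.*

*(b) A cover $F_2$ of $\mathcal N^2$ of load at most a given $\lambda>0$ yields a cover $F$ of $\mathcal N$ of load at most $\sqrt{8\lambda}$. Membership in $F$ is decided by at most $2d$ membership queries to $F_2$.*

*Proof.* (a) Take the walks with at least $K/2$ steps in the given cover. They form a cover of $\mathcal N^K$. For a fixed set of $K/2$ positions, the walks from $v$ that use the cover at those positions have total weight at most $\delta^{K/2}$. There are at most $2^K$ such sets.

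(b) Put $\tau=\sqrt{\lambda/2}$ and $Z(e)=\sum_{f:(e,f)\in F_2}p(f)$. Let
$$F=\{e:Z(e)\ge\tau\}\cup\{e:Z(\bar e)<\tau\}.$$
If $e$ is not in the first set, then $\bar e$ is in the second. So $F$ is a cover. Since $\sum_{e\in E_v}p(e)Z(e)\le\lambda$, the first set has load at most $\lambda/\tau$.

Let $U$ consist of the arcs of the second set with tail $v$. For any $e,f\in U$, possibly equal, the walks $(\bar e,f)$ and $(\bar f,e)$ are reverses of each other, so one of them is in $F_2$. Hence
$$\tfrac12p(U)^2\le\sum_{e\in U}p(e)Z(\bar e)\le\tau p(U),$$
and $p(U)\le2\tau$. The load of $F$ is at most $\lambda/\tau+2\tau=\sqrt{8\lambda}$. $\square$

Now let $K\ge8$ be the least power of two with $K\ge4(\sqrt{\log n}+\log d)$, and put $m=\beta K$. By Claim 4.6(a), $\mathcal N^K$ has a cover of load at most $\delta=2^{-64m}$.

Apply Proposition 3.3 to $\mathcal N^K$. The resulting graph has a $\rho$-orientation, maximum degree at most $D=2^{64m}\rho$, and at most $N=16nd^{3K}$ vertices. Moreover,
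$$m^2\ge K^2\ge16\log n+4K\log d\ge\log N.$$
So Proposition 4.5 applies. With the required probability, it gives a $\kappa\rho$-orientation with $\kappa=6\cdot4^{-m}/\delta$. Since $L=\lceil K\log d\rceil\le K^2$, we obtain a cover of $\mathcal N^K$ of load at most
$$4\delta+24L4^{-m}\le28K^24^{-m}\le4^{(1-\beta)K}.$$

Apply Claim 4.6(b) a total of $\log K$ times. Each application replaces $\lambda/8$ by its square root. We end with a cover of $\mathcal N$ of load at most $8\cdot4^{1-\beta}=32\cdot4^{-\beta}$.

It remains to count probes. One query to the final cover makes at most $\prod_{i<\log K}2d^{2^i}\le Kd^K$ queries to the cover of $\mathcal N^K$. Each of these makes $d^{O(K)}$ orientation queries. An orientation query makes $2^{O(\beta K)}$ graph probes, and each graph probe is simulated with $d^{O(K)}$ probes to $\mathcal N$. The total is $(2^\beta d)^{O(K)}$. $\square$

## 5 Applications

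### 5.1 Orientation within one of the optimum

We use the following form of degree splitting [GHK+17]. On multigraphs of constant degree, $O(\log\log n)$ randomized LOCAL rounds suffice, with high probability, to give each vertex $v$ out-degree at most $\lfloor\deg v/2\rfloor+1$.

The main theorem of [GHK+17] is stated for deterministic algorithms, so we recall how this form follows. Their "Outdegree 2" lemma gives two outgoing edges to every vertex of degree at least $5$, in $O(\log\log n)$ randomized rounds. Each such vertex *splices* these edges, replacing $vu,vw$ by $uw$. After constantly many repetitions, all degrees are at most $4$. A reversed sinkless orientation [GS17], found within the same round bound, gives an incoming edge to each vertex of degree at least $3$. Undoing a splice adds one incoming and one outgoing edge.

**Theorem 5.1.** *Fix $\Delta$. Given an integer $\rho$ and a graph of maximum degree at most $\Delta$ that has a $\rho$-orientation, an LCA finds a $(\rho+1)$-orientation with high probability, using $2^{O(\sqrt{\log n})}$ probes per query.*

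*Proof.* Start with $j=2\Delta+1$. Solve (1) with $\epsilon=2^{-j}/\Delta$ by Theorem 4.3. Round the two shares of each edge to nearest multiples of $2^{-j}$, keeping their sum equal to $1$. Define the *excess* of a vertex as the integer
$$s=2^j\,(\text{total share}-\rho).$$
Initially $s\le(\Delta+1)/2\le\Delta$.

One rounding step lowers $j$ by one. Apply degree splitting to the edges whose shares are odd multiples of $2^{-j}$. On each such edge, move a share of $2^{-j}$ from the head to the tail. Out-degree exceeds in-degree by at most $2$, so the new excess is at most $\lfloor s/2\rfloor+1$. After $\Delta$ steps every excess is at most $2$. Both of the conditions $s\le2$ and $s\le1$ are preserved by later steps.

Compute a proper $(\Delta+1)$-coloring in $O(\log^*n)$ rounds [Lin92]. In each of the remaining $\Delta+1$ steps, we protect a different color class. Before the splitting, each protected vertex splices its odd edges in pairs, leaving at most one. Its out-degree then exceeds its in-degree by at most $1$, so its new excess is at most $\lceil s/2\rceil\le1$.

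At $j=0$ all shares are integral and all excesses are at most $1$. This is a $(\rho+1)$-orientation. The rounding takes $O(\log\log n)$ rounds, so simulating it multiplies the probe complexity by $\operatorname{poly}(\log n)$. $\square$

By Theorem 4.1 with $r=2$, the order of the exponent is optimal even for forests of degree $8$.

### 5.2 Programs with an objective

**Theorem 5.2.** *Fix $\Delta$ and $\epsilon$. Given a feasible $\Delta$-sparse program and $c\in[-1,1]^J$, let $\mathrm{OPT}$ be the maximum of $c\cdot x$ over feasible points. With high probability, an LCA with $2^{O(\sqrt{\log n})}$ probes per query finds an $\epsilon$-solution $x$ with $c\cdot x\ge\mathrm{OPT}-\epsilon n$.*

*Proof.* Put $\eta=\epsilon/2$, $R=\lceil2/\eta\rceil$ and $M=6\Delta^R/\eta^3$. The concave function
$$\Psi(y)=c\cdot y-M\sum_i\max\{0,a_i\cdot y-b_i\}^2$$
has a $2M\Delta$-Lipschitz gradient. So $t$ steps of projected gradient ascent from $0$ come within $O(M\Delta n/t)$ of its maximum over the box [Bub15, Theorem 3.7]. In $O(1)$ rounds we thus find $y$ with $\Psi(y)\ge\mathrm{OPT}-\eta n$.

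It follows that $c\cdot y\ge\mathrm{OPT}-\eta n$, and that at most $3n/(M\eta^2)$ constraints are violated by more than $\eta$. Let $S$ be the set of these constraints.

Let $z$ be an $\eta$-solution from Theorem 4.3. For $v\in V$, put $\lambda_v=\min\{1,\operatorname{dist}_H(v,S)/R\}$. Output $x_j=\lambda_jy_j+(1-\lambda_j)z_j$. Since $\lambda$ vanishes on $S$ and changes by at most $1/R$ along an edge,
$$a_i\cdot x\le\lambda_i\,a_i\cdot y+(1-\lambda_i)\,a_i\cdot z+2/R\le b_i+2\eta.$$
Finally, $x$ differs from $y$ in at most $\Delta^R|S|\le\eta n/2$ coordinates. This lowers the objective by at most $\eta n$. $\square$

### 5.3 Dynamic and massively parallel algorithms

We use two known results on simple $N$-vertex graphs of arboricity at most $\alpha$.

- For every fixed $c$, the deterministic algorithm of Brodal and Fagerberg [BF99] maintains an $O_c(\alpha)$-orientation of an initially empty graph in $O_c(\alpha+\log^{(c+1)}N)$ amortized time per edge update. This is proved in [DENS26], building on [HW26].
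- If $\alpha\le(\log N)^{O(\log\log N)}$, a deterministic MPC algorithm finds an $O(\alpha\log\log N)$-orientation in $\operatorname{poly}(\log\log N)$ rounds. It uses $N^\delta$ local memory, for any fixed $\delta>0$, and near-linear total memory [GG25].

A simple graph with a $\rho$-orientation has arboricity at most $2\rho$, so either result can serve as the oracle of Theorem 3.1.

**Theorem 5.3.** *Fix $\Delta$, $\epsilon$, an integer $c\ge1$, and $\delta>0$.*

1. *Suppose a program on $n$ variables and constraint slots starts with no constraints, and remains feasible and $\Delta$-sparse as constraints are inserted and deleted. An explicit $\epsilon$-solution can be maintained deterministically in $O(\log^{(c)}n)$ amortized time per update, after $O(n)$ initialization.*
2. *An $\epsilon$-solution of a feasible $\Delta$-sparse program can be found deterministically in $\operatorname{poly}(\log\log n)$ MPC rounds, with $n^\delta$ local memory and $\tilde O(n)$ total memory.*

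*Proof.* For the first part, $\kappa$, $k$, $T$ and $\rho$ are constants. We store all $T$ phases of Algorithm 1, with a separate dynamic orientation for each. After an update, we repair the phases in order.

A change to the program or to an earlier phase changes $O(1)$ edges in the graph of the current phase. We perform all deletions before all insertions. Every intermediate graph is then a subgraph of the old or the new graph, and so has arboricity at most $2\rho$.

Each edge change or flip in turn changes $O(1)$ stored values. Thus each phase multiplies the total work by $O(\log^{(c+1)}n)$. The amortized update time is $O((\log^{(c+1)}n)^T)=O(\log^{(c)}n)$.

For the second part, take $\kappa=O(\log\log n)$. Then $k=O(\log\log\log n)$, $T=O(k^2)$ and $\Delta^{O(k)}=\operatorname{poly}(\log\log n)$. The oracle graphs have size $\tilde O(n)$ and arboricity $\operatorname{poly}(\log\log n)$. Each LOCAL round uses messages of $\Delta^{O(k)}$ words on a constant-degree graph, and is simulated in $O(1)$ MPC rounds. $\square$
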